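\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{obser}[theorem]{Observation}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{de}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cd}{cd}
\numberwithin{equation}{section}

\begin{document}

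\title{The number of generators of Bieberbach groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bieberbach group, flat manifold, number of generators, Hirsch length,
medial quandle, isotope.}
\subjclass[2020]{Primary: 20H15. Secondary: 20F05, 20F19, 20N02, 57S30.}

\begin{abstract}
We prove the conjecture of Dekimpe and Penninckx that the fundamental group of a
closed flat $n$-manifold can be generated by $n$ elements. More generally, a
finitely generated group of finite Hirsch length $h$ is generated by a finite
subgroup and $h$ further elements. Hence the bound holds also for almost flat
manifolds and for all closed aspherical manifolds with an elementary amenable
fundamental group. The main step uses an isotope of a medial quandle to split an
orbit of a crystallographic group into few copies of an abelian group.
\end{abstract}

\maketitle

\section{Introduction}

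A \emph{crystallographic group} of dimension $n$ is a discrete cocompact group
of isometries of $\R^n$. By a theorem of Bieberbach (see e.g. \cite{Cha}), such
a group $\Gamma$ fits into an exact sequence
\[
0\to T\to\Gamma\to G\to 1,
\]
where $T\cong\Z^n$ consists of the translations in $\Gamma$ and $G$ is a finite
group acting faithfully on $T$, called the \emph{point group} or the
\emph{holonomy group}. Torsion-free crystallographic groups are called
\emph{Bieberbach groups}. They are exactly the fundamental groups of closed flat
manifolds.

\begin{convention}
Manifolds are connected, $p$ and $q$ are primes, and $d(\Gamma)$ is the least
number of generators of a group $\Gamma$.
\end{convention}

Gromov \cite{Gr78} bounded $d(\pi_1(M))$ in terms of the dimension for all
closed manifolds $M$ of non-negative sectional curvature. For a crystallographic
group one can generate $T$ and $G$ separately, and the results on finite linear
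groups in \cite{KR,HRD} give $d(\Gamma)\le 2n$. The $n$-th power of the infinite
dihedral group attains this bound. Dekimpe and Penninckx conjectured (see
\cite{ADPP,Chu}) that
\begin{equation}\label{eq:DP}
d(\Gamma)\le n\quad\text{for every Bieberbach group $\Gamma$ of dimension $n$.}
\end{equation}
In other words, no flat manifold should need more generators than the torus.

Several cases of the conjecture are known. Yal\c{c}\i n \cite{Ya} proved one of
its consequences: if $(\Z/p)^r$ acts freely on an $n$-torus then $r\le n$. Adem,
Dekimpe, Petrosyan and Putrycz \cite{ADPP} obtained \eqref{eq:DP} when $G$ is a
$p$-group for an odd $p$. Chung \cite{Chu} obtained it when $G$ is generated by
two elements and when $|G|$ is prime to $6$. According to \cite{Chu}, it was also
verified for elementary abelian $G$ and for $n\le 6$. A related theorem of Klopsch
\cite{Kl} says that a torsion-free $p$-adic analytic pro-$p$ group of dimension
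$n$ has $n$ topological generators, again for odd $p$. To the best of our
knowledge, \eqref{eq:DP} has been open even for $2$-groups $G$.

In this paper we prove the conjecture in full [Corollary~\ref{cor:DP}]. It
follows from a statement which allows torsion and is therefore better suited to
induction: \emph{a finitely generated group of finite Hirsch length $h$ is
generated by a finite subgroup together with $h$ elements}
[Theorem~\ref{th:main}].

The main tool has an analogue in the theory of the Yang-Baxter equation. Jedli\v cka,
Pilitowska and Zamojska-Dzienio \cite{JPZ} described the involutive solutions of
multipermutation level~$2$ as follows. The left translations $L_x$ of such a
solution satisfy the medial law. One fixes an element $e$ and passes to the
\emph{isotope} with left translations $L_xL_e^{-1}$. These commute, and the
underlying set becomes a disjoint union of abelian groups, each generated by the
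constants through which the isotope acts on it \cite[Theorem 3.6, Lemma 4.2 and
Corollary 4.14]{JPZ}. The decomposition goes back to the affine meshes of
\cite{JPSZ}. We apply a similar procedure, in the language of \cite{JPZ}, to the rotations $L_x$ about the points
of one orbit of a crystallographic group. The constants are then translations
which belong to the group, and the orbit consists of at most $2^n$ copies of the
abelian group they generate. We use the $n$ generators to connect these copies,
and the constants require no additional generators.

In Section~2 we reduce the problem to crystallographic groups whose point group
is irreducible over $\Q$. The reduction resembles Calabi's fibration of a flat
manifold over a torus (see \cite{Cha}), with an orbifold as the base.

In Section~3 we construct the isotope and settle the case when the point group
has a normal subgroup of prime order without fixed vectors
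[Theorem~\ref{th:rot}]. This already proves \eqref{eq:DP} for supersolvable
holonomy, and so for $2$-groups [Corollary~\ref{cor:super}]. Up to this point
the arguments are elementary.

In Section~4 we estimate abelian quotients, and in Section~5 we combine these
estimates with the case of $2$-groups to treat the remaining irreducible groups
[Theorem~\ref{th:irr}]. Here we quote two results which depend on the
classification of finite simple groups. Finally, in Section~6 we prove the main
theorem and translate it into the language of manifolds.

\section{Crystallographic quotients}

This section fixes the notation and prepares the induction on the Hirsch length.

A \emph{lattice} in a finite-dimensional rational vector space $V$ is a finitely
generated subgroup which spans $V$. We use the rational model of
crystallographic groups.

\begin{de}
A \emph{crystallographic group in $V$} is a group $\Delta$ of affine
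transformations of $V$ whose translations form a lattice $T$ and whose linear
parts form a finite group $G\le\GL(V)$. Its \emph{dimension} is $\dim V$. It is
\emph{irreducible} if $V$ is a simple $\Q G$-module.
\end{de}

We identify a vector with the translation by this vector. The stabilizer in
$\Delta$ of a point embeds into $G$, so it is finite. We write $V^K$ for the
space of vectors fixed by $K$. If $\Delta$ is irreducible then
\begin{equation}\label{eq:nofix}
V^K=0\quad\text{for every normal subgroup } K\neq 1 \text{ of } G,
\end{equation}
because $V^K$ is a proper submodule.

\begin{de}
A group $\Gamma$ has \emph{finite Hirsch length} if it has a finite subnormal
series in which every factor is infinite cyclic or locally finite. The number
$h(\Gamma)$ of infinite cyclic factors is the \emph{Hirsch length} of $\Gamma$.
\end{de}

By the Schreier refinement theorem, $h(\Gamma)$ does not depend on the series.
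The class is closed under subgroups, quotients and extensions, and $h$ is
monotone on subgroups and additive in extensions. All virtually polycyclic
groups belong to the class. The Hirsch length of a crystallographic group is its
dimension.

\begin{de}
For a finitely generated group $\Gamma$, we denote by $\rho(\Gamma)$ the least
$k$ such that $\Gamma=\langle F,\gamma_1,\dots,\gamma_k\rangle$ for a finite
subgroup $F$ and some $\gamma_1,\dots,\gamma_k\in\Gamma$.
\end{de}

If $\Gamma$ is torsion-free then $\rho(\Gamma)=d(\Gamma)$. Our aim is the
inequality $\rho(\Gamma)\le h(\Gamma)$.

A \emph{cocycle} of $\Gamma$ with values in a $\Gamma$-module $S$ is a mapping
$c\colon\Gamma\to S$ with $c(\gamma\delta)=c(\gamma)+\gamma c(\delta)$. Cocycles
form the group $Z^1(\Gamma,S)$. The second cohomology of a finite group with
coefficients in a rational vector space is zero. Hence the inflation-restriction
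sequence gives the following.

\begin{obser}\label{ob:ext}
Let $N$ be a normal subgroup of finite index in $\Gamma$ and let $V$ be a
$\Q[\Gamma/N]$-module. Every $\Gamma$-equivariant homomorphism $N\to V$ is the
restriction of a cocycle $\Gamma\to V$.
\end{obser}

\begin{lemma}\label{lm:quot}
Let $\Gamma$ be a finitely generated group and let $N$ be a normal subgroup of
finite index such that $N/N'$ is infinite. Then $\Gamma$ maps onto an
irreducible crystallographic group of positive dimension whose point group is a
quotient of $\Gamma/N$.
\end{lemma}

\begin{proof}
The group $N$ is finitely generated, so $(N/N')\otimes\Q$ is a non-zero
finite-dimensional $\Q[\Gamma/N]$-module. Let $V$ be a simple quotient of this
module. By Observation~\ref{ob:ext}, the natural mapping $N\to V$ extends to a
cocycle $c$. Let $\gamma\in\Gamma$ act on $V$ by $y\mapsto\gamma y+c(\gamma)$.
The linear parts form a quotient of $\Gamma/N$. The translations in the image
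contain the lattice $c(N)$ as a subgroup of finite index, hence they form a
lattice.
\end{proof}

\begin{lemma}\label{lm:red}
Let $\Gamma$ be a finitely generated group of finite Hirsch length which maps
onto a crystallographic group $\Delta$ of dimension $n$. If $\rho(\Delta)\le n$
then $\Gamma$ has a finitely generated subgroup $Y$ such that
\[
h(Y)\le h(\Gamma)-n\quad\text{and}\quad\rho(\Gamma)\le\rho(Y)+n.
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be generated by a finite subgroup $F$ and by the images of
$\gamma_1,\dots,\gamma_n\in\Gamma$. The preimage $\Gamma_F$ of $F$ has Hirsch
length $h(\Gamma)-n$, and $\Gamma=\langle\Gamma_F,\gamma_1,\dots,\gamma_n\rangle$.
Since $\Gamma$ is finitely generated, we can replace $\Gamma_F$ in this equality
by a finitely generated subgroup $Y\le\Gamma_F$.
\end{proof}

\begin{example}
The Hantzsche-Wendt group is the Bieberbach group generated by
\[
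\alpha(a,b,c)=(a+\tfrac12,\,\tfrac12-b,\,-c)\quad\text{and}\quad
\beta(a,b,c)=(-a,\,b+\tfrac12,\,\tfrac12-c).
\]
It acts on the first coordinate as the infinite dihedral group $D_\infty$. We
have $d(D_\infty)=2$ but $\rho(D_\infty)=1$, with $F$ generated by the image of
$\beta$. The group $\Gamma_F$ is the stabilizer of the plane $a=0$, and it is
the fundamental group of the Klein bottle. Thus torsion appears in the quotient
even if we are interested in torsion-free groups only.
\end{example}

We shall use the next computation twice.

\begin{lemma}\label{lm:z}
Let $M$ be a lattice of rank $n$ and let $z$ be an automorphism of $M$ of order
$p$ which fixes no non-zero vector. Then
\[
|M:(1-z)M|=p^{n/(p-1)}\quad\text{and}\quad
(1-z)^pM\subseteq pM\subseteq(1-z)M.
\]
\end{lemma}

\begin{proof}
We have $1+z+\dots+z^{p-1}=0$. Hence the characteristic polynomial of $z$ is a
power of the $p$-th cyclotomic polynomial, and $\det(1-z)=p^{n/(p-1)}$. The
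inclusions follow from $(1-z)^p\equiv 1-z^p\pmod p$ and from
$p=\sum_{i=0}^{p-1}(1-z^i)$.
\end{proof}

\section{Isotopes of quandles of rotations}

Now we give an analogue of the construction of \cite{JPZ} for crystallographic groups.
Until Theorem~\ref{th:rot}, $\Delta$ is a crystallographic group in a space $V$
of dimension $n\ge1$, with lattice $T$ and point group $G$, and $z\in G$
satisfies
\begin{equation}\tag{$\ast$}
z\text{ has order }p,\qquad\langle z\rangle\trianglelefteq G,\qquad
V^{\langle z\rangle}=0.
\end{equation}

Choose an element of $\Delta$ with linear part $z$. Since $1-z$ is invertible,
this element has a unique fixed point $e$. We take $e$ as the origin of $V$. Let
$F$ be the stabilizer of $e$ in $\Delta$ and let $X=\Delta e$ be its orbit. For
$x\in X$, the \emph{rotation about $x$} is the affine mapping with linear part
$z$ which fixes $x$, that is,
\[
L_x(y)=(1-z)x+zy.
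\]
The chosen element is $L_e$, and $L_e\in F$. Dividing by it, we get
\begin{equation}\label{eq:iso}
L_xL_e^{-1}(y)=y+c_x,\quad\text{where}\quad c_x=(1-z)x.
\end{equation}
We call the vectors $c_x$ the \emph{constants}.

\begin{lemma}\label{lm:const}
Let $H$ be a subgroup of $\Delta$ containing $L_e$. Then $H$ contains $L_x$ and
the translation $c_x$, for every $x\in He$.
\end{lemma}

\begin{proof}
Let $x=\gamma e$, where $\gamma\in H$ has linear part $g$. By $(\ast)$ we have
$g^{-1}zg=z^k$ for some $k$. The element $\gamma L_e^k\gamma^{-1}$ of $H$ fixes
$x$ and has linear part $z$, so it equals $L_x$. The rest follows from
\eqref{eq:iso}.
\end{proof}

\begin{remark}
By Lemma~\ref{lm:const} with $H=\Delta$, every $L_x$ permutes $X$. The operation
$x\circ y=L_x(y)$ is idempotent and satisfies
$(x\circ y)\circ(u\circ v)=(x\circ u)\circ(y\circ v)$. Thus $(X,\circ)$ is a
\emph{medial quandle}. Its \emph{$L_e^{-1}$-isotope}, in the sense of
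\cite[Definition 4.5]{JPZ}, has the operation
\[
x\ast y=x\circ L_e^{-1}(y)=y+c_x.
\]
In \cite{JPZ} the constant depends only on the orbits of $x$ and $y$. This fails
here, since $(X,\circ)$ is not $2$-permutational. The part of the construction
which rests on mediality remains valid: the orbits of the isotope are abelian
groups generated by the constants.
\end{remark}

We define two subgroups of $V$:
\[
\Lambda=\langle x\mid x\in X\rangle\quad\text{and}\quad
A=\langle c_x\mid x\in X\rangle=(1-z)\Lambda.
\]

\begin{proposition}\label{pr:mesh}
The group $\Lambda$ is a $G$-invariant lattice, and $A$ is a normal subgroup of
$\Delta$ with $p\Lambda\subseteq A\subseteq T$. The set $X$ is a disjoint union
of $|\Delta:AF|$ cosets of $A$, and
\[
|\Delta:AF|\le p^{n/(p-1)}.
\]
\end{proposition}

\begin{proof}
Lemma~\ref{lm:const} gives $A\subseteq T$, and clearly $T\subseteq X$. Hence
$T\subseteq\Lambda\subseteq(1-z)^{-1}T$ and $\Lambda$ is a lattice. If
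$\gamma\in\Delta$ has linear part $g$ and $x\in X$ then
$gx=\gamma x-\gamma e\in\Lambda$. So $\Lambda$ is $G$-invariant. Writing
$gzg^{-1}=z^k$, we obtain $gA=(1-z^k)\Lambda\subseteq A$. Therefore $A$ is
normal in $\Delta$.

The orbits of $A$ on $X$ are cosets of $A$ in $\Lambda$. The group $\Delta$
permutes them transitively, and the stabilizer of the coset containing $e$ is
$AF$. Hence $|\Delta:AF|\le|\Lambda:A|$, and Lemma~\ref{lm:z} gives the
remaining claims.
\end{proof}

The following lemma takes care of the primes different from $p$.

\begin{lemma}\label{lm:basis}
Let $u_1,\dots,u_n\in\Lambda$ and suppose that $p=2$ or $u_n=0$. Then there are
vectors $v_i\in u_i+p\Lambda$ which generate a subgroup of $\Lambda$ whose index
is a power of $p$.
\end{lemma}

\begin{proof}
Identify $\Lambda$ with $\Z^n$. The matrix with columns $u_i$, reduced modulo
$p$, has determinant $0$ or $1$. Hence it can be written as $U_1DU_2$, where
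$U_1,U_2\in\SL_n(\F_p)$ and $D$ is diagonal with entries $0$ and $1$. Lift $U_1$
and $U_2$ to $\SL_n(\Z)$, and lift $D$ to a diagonal matrix with diagonal
entries $p$ and $1$. The columns of the product of the lifts are the required
vectors.
\end{proof}

\begin{theorem}\label{th:rot}
Let $\Delta$ be a crystallographic group of dimension $n$ whose point group
contains an element $z$ satisfying $(\ast)$. Then $\rho(\Delta)\le n$.
\end{theorem}

\begin{proof}
Start with the subgroup $AF$ and adjoin elements $\gamma_1,\gamma_2,\dots$, each
lying outside the subgroup generated so far. Every step at least halves the
index. By Proposition~\ref{pr:mesh}, we reach $\Delta$ after
\[
k\le\frac{\log_2p}{p-1}\,n
\]
steps. Thus $k\le n$, and $k<n$ if $p$ is odd. Put $\gamma_i=1$ for $k<i\le n$.

The equality $\Delta=A\langle F,\gamma_1,\dots,\gamma_n\rangle$ is preserved if
we multiply the elements $\gamma_i$ on the left by translations from
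$p\Lambda\subseteq A$. By Lemma~\ref{lm:basis}, we may therefore assume that the
points $\gamma_1e,\dots,\gamma_ne$ generate a subgroup of $p$-power index in
$\Lambda$.

Let $H=\langle F,\gamma_1,\dots,\gamma_n\rangle$ and let $\Lambda_H$ be the
subgroup of $\Lambda$ generated by the orbit $He$. It is invariant under $z$,
since $L_e\in H$. From $\Delta=AH$ we get $X=He+A$, and hence
$\Lambda=\Lambda_H+(1-z)\Lambda$. By iteration and Lemma~\ref{lm:z},
\[
\Lambda=\Lambda_H+(1-z)^{pj}\Lambda=\Lambda_H+p^j\Lambda
\quad\text{for every }j\ge1.
\]
The index of $\Lambda_H$ is a power of $p$, so $\Lambda_H=\Lambda$. According to
Lemma~\ref{lm:const}, the group $H$ contains $(1-z)\Lambda_H=A$. Therefore
$H=AH=\Delta$.
\end{proof}

\begin{example}
Let $\Delta=\Z^n\rtimes\{\pm1\}$ and $z=-1$. Then $X=\Lambda=\Z^n$ is a union of
$2^n$ cosets of $A=2\Z^n$. The group $\Delta$ maps onto $(\Z/2)^{n+1}$ and its
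finite subgroups have order at most $2$. Hence $\rho(\Delta)=n$, and both
Proposition~\ref{pr:mesh} and Theorem~\ref{th:rot} are sharp.
\end{example}

\begin{example}
Let $\Delta$ be the plane group generated by $T=2\Z^2$, by $L_e=-1$ and by
$\gamma(a,b)=(a+1,1-b)$. Here $X=\Lambda=\{(a,b)\in\Z^2\mid a\equiv b\pmod 2\}$
and $A=2\Lambda$. The element $\gamma$ acts on the four cosets of $A$ as follows:
\[
\begin{array}{c|cccc}
x & (0,0)&(1,1)&(2,0)&(3,1)\\ \hline
\gamma x \bmod A& (1,1)&(2,0)&(3,1)&(0,0)
\end{array}.
\]
We have $|G|/|F|=2$ and $|T:A|=2$. The index $|\Delta:AF|=4$ thus measures the
missing part of the point group and the missing part of the lattice together.
The orbit of $e$ under $\gamma$ generates $\Lambda$, so
$\Delta=\langle L_e,\gamma\rangle$.
\end{example}

\begin{corollary}\label{cor:super}
Let $\Gamma$ have a finitely generated abelian normal subgroup $N$ such that
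$\Gamma/N$ is finite and supersolvable. Then $\rho(\Gamma)\le h(\Gamma)$.
\end{corollary}

\begin{proof}
We use induction on $h(\Gamma)$. If $\Gamma$ is finite then $\rho(\Gamma)=0$.
Otherwise Lemma~\ref{lm:quot} gives an irreducible crystallographic quotient
$\Delta$ of dimension $n\ge1$ with a supersolvable point group $G$. If $G=1$
then $\Delta\cong\Z$. If $G\ne1$ then $G$ has a normal subgroup of prime order,
and $(\ast)$ holds by \eqref{eq:nofix}. In both cases $\rho(\Delta)\le n$. The
assumption on $\Gamma$ is inherited by subgroups, so Lemma~\ref{lm:red}
completes the induction.
\end{proof}

\section{Abelian quotients}

A general point group need not have a normal subgroup of prime order. We shall
approach it through its Sylow subgroups, and for this we need two estimates. For
a finitely generated group $\Gamma$, put $d_p(\Gamma)=\dim\Hom(\Gamma,\F_p)$.

\begin{fact}\label{f:p}
Let $P$ be a finite $p$-group.
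\begin{enumerate}
\item If $P\le\GL_n(\Q)$ then $P$ is isomorphic to a subgroup of the wreath
product $S_p\wr S_r$, where $r=\lfloor n/(p-1)\rfloor$
\textup{\cite[\S1.4 and Theorem $1'$]{Se}}.
\item If $P$ is a permutation group of degree $m$ then $|P/P'|\le p^{m/p}$
\textup{\cite{KP}}.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lm:syl}
Let $P$ be a finite $p$-subgroup of $\GL_n(\Q)$. Then $d(P)\le n/(p-1)$. If
$p=2$ and $-1\notin P$ then $d(P)\le n-1$.
\end{lemma}

\begin{proof}
The group $S_p\wr S_r$ acts faithfully on $pr$ points. Hence the first claim
follows from Fact~\ref{f:p} and the Burnside basis theorem. For the second one,
apply the first claim to $P\times\{\pm1\}$.
\end{proof}

\begin{lemma}\label{lm:coinv}
Let $K\le\GL(V)$ be a finite group preserving a lattice $T$ of rank $n$, and let
$V^K=0$. Then
\[
\dim\Hom_K(T,\F_p)\le\frac n{p-1},
\]
where $K$ acts trivially on $\F_p$. If $p$ does not divide $|K|$ then
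$\Hom_K(T,\F_p)=0$.
\end{lemma}

\begin{proof}
The sum of all elements of $K$ acts on $T$ as zero and on $\F_p$ as $|K|$. This
proves the last claim.

For a finite abelian group $B$, let $B[p]$ be the subgroup annihilated by $p$
and let $\rk_pB=\dim B[p]$. If a finite group $J$ acts on a lattice $M$ with
$M^J=0$ then the cohomology sequence of the multiplication by $p$ gives
\begin{equation}\label{eq:H1}
(M/pM)^J\cong H^1(J,M)[p].
\end{equation}
For $J=K$ and $M=\Hom(T,\Z)$, the left-hand side is $\Hom_K(T,\F_p)$. The
restriction to a Sylow $p$-subgroup $P$ of $K$ is injective on $H^1(K,M)[p]$. It
is therefore enough to show that
\[
\rk_pH^1(P,M)\le\frac{m}{p-1}
\]
for every lattice $M$ of rank $m$ with an action of $P$.

If $M_1$ is a submodule such that $M/M_1$ is torsion-free, the exact sequence
$H^1(P,M_1)\to H^1(P,M)\to H^1(P,M/M_1)$ of finite groups shows that the claim
for $M$ follows from the claims for $M_1$ and $M/M_1$. So we may assume that
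$M\otimes\Q$ is simple. If the action is trivial then $H^1(P,M)=\Hom(P,\Z)=0$.
Otherwise the image of $P$ in $\GL(M)$ has a central element $z$ of order $p$,
and $z$ fixes no non-zero vector. By \eqref{eq:H1}, the group $H^1(P,M)[p]$
embeds into the kernel of $1-z$ on $M/pM$. This kernel has the same order as the
cokernel, which is $p^{m/(p-1)}$ by Lemma~\ref{lm:z}.
\end{proof}

\section{Irreducible crystallographic groups}

We turn to the irreducible groups not covered by Theorem~\ref{th:rot}, such as
the space groups with the tetrahedral point group $A_4$. We first generate the
point group, then any given finite quotient, and at last the group itself. The
finite subgroup is supplied by Section~3.

We need three results on finite groups. The first two rely on the classification
of finite simple groups.

\begin{fact}\label{f:fin}
Let $J$ be a finite group.
\begin{enumerate}
\item If every Sylow subgroup of $J$ can be generated by $k$ elements then
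$d(J)\le k+1$ \textup{(Guralnick \cite{Gu}, Lucchini \cite{Lu})}.
\item If $S$ is a faithful simple $\F_pJ$-module then $|H^1(J,S)|<|S|$
\textup{(Aschbacher and Guralnick \cite{AG})}.
\item If $N\trianglelefteq J$ and $N\cap P$ lies in the Frattini subgroup of a
Sylow $p$-subgroup $P$ of $J$ then $N$ has a normal $p$-complement
\textup{(Tate, see \cite[IV.4.7]{Hu})}.
\end{enumerate}
\end{fact}

\begin{convention}\label{cv:irr}
In the next four lemmas, $\Delta$ is an irreducible crystallographic group of
dimension $n$ with lattice $T$. Its point group $G$ is non-trivial and has no
normal subgroup of prime order. We denote by $\Delta_2$ the preimage in $\Delta$
of a Sylow $2$-subgroup of $G$. Using Corollary~\ref{cor:super}, we fix a finite
subgroup $F$ such that $\Delta_2$ is generated by $F$ and $n$ further elements.
\end{convention}

\begin{lemma}\label{lm:G}
We have $n\ge3$ and $d(G)\le n$. If $K$ is a normal subgroup of $G$ and
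$\widetilde K$ is its preimage in $\Delta$ then
\[
d_2(\widetilde K)\le2n-1\quad\text{and}\quad d_p(\widetilde K)\le n
\ \text{ for odd }p.
\]
\end{lemma}

\begin{proof}
Finite subgroups of $\GL_1(\Q)$ and $\GL_2(\Q)$ are cyclic or dihedral, and the
non-trivial ones have a normal subgroup of prime order. Hence $n\ge3$. Moreover,
$-1\notin G$, since $\{\pm1\}$ would be a normal subgroup. By
Lemma~\ref{lm:syl}, every subgroup of $G$ of prime power order can be generated
by $n-1$ elements. So $d(G)\le n$ by Fact~\ref{f:fin}(1).

If $K=1$ then $\widetilde K=T$ and $d_p(\widetilde K)=n$. Let $K\ne1$ and let
$P$ be a Sylow $p$-subgroup of $K$. Restricting homomorphisms to $T$ and using
\eqref{eq:nofix} and Lemma~\ref{lm:coinv}, we obtain
\begin{equation}\label{eq:dp}
d_p(\widetilde K)\le d_p(K)+\dim\Hom_K(T,\F_p)\le d(P)+\frac n{p-1}.
\end{equation}
Both bounds now follow from Lemma~\ref{lm:syl}.
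\end{proof}

\begin{lemma}\label{lm:coc}
Let $S$ be a simple $\F_pG$-module. At most $|S|^n$ cocycles $\Delta\to S$
vanish on $F$.
\end{lemma}

\begin{proof}
Suppose first that $S=\F_p$ is trivial, so that cocycles are homomorphisms. For
odd $p$, use Lemma~\ref{lm:G} with $K=G$. A homomorphism $\Delta\to\F_2$ is
determined by its restriction to the subgroup $\Delta_2$ of odd index. By the
choice of $F$, at most $2^n$ of these restrictions vanish on $F$.

Now let $S$ be non-trivial and let $K$ be the kernel of the action of $G$ on
$S$. Consider the finite field $E=\End_G(S)$ and put
\[
s=\dim_{\F_p}S,\qquad r=\dim_ES,\qquad t=\dim_E\Hom_\Delta(\widetilde K,S),
\]
where $\Delta$ acts on $\widetilde K$ by conjugation. There is an exact sequence
of vector spaces over $E$
\[
0\to Z^1(G/K,S)\to Z^1(\Delta,S)\to\Hom_\Delta(\widetilde K,S).
\]
The coboundaries of $G/K$ form a space of dimension $r$, and
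$\dim_EH^1(G/K,S)\le r-1$ by Fact~\ref{f:fin}(2). Hence
$\dim_EZ^1(\Delta,S)\le2r-1+t$. It suffices to prove that $t\le n-1$, because
then
\[
\dim_EZ^1(\Delta,S)\le 2r+n-2=nr-(n-2)(r-1)\le nr.
\]

A basis of $\Hom_\Delta(\widetilde K,S)$ over $E$ defines a homomorphism
$\widetilde K\to S^t$. It is onto, as every proper submodule of $S^t$ is
annihilated by a non-zero $E$-linear combination of the projections. Therefore
$ts\le d_p(\widetilde K)\le2n-1$. This gives $t\le n-1$ whenever $s\ge2$.

It remains to exclude the case $s=1$, $t\ge n$. In this case $G/K$ is a
non-trivial subgroup of $\F_p^\times$, so $p$ is odd. Also $K\ne1$, since $G$ is
not cyclic. Let $P$ be a Sylow $p$-subgroup of $K$. By \eqref{eq:dp} and
Lemmas~\ref{lm:syl} and~\ref{lm:coinv}, the inequality $d_p(\widetilde K)\ge n$
forces
\[
p=3\quad\text{and}\quad d_3(K)=d(P)=\dim\Hom_K(T,\F_3)=n/2.
\]
Let $N$ be the intersection of the kernels of all homomorphisms $K\to\F_3$. The
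group $P$ maps onto $K/N\cong\F_3^{\,d(P)}$, so $N\cap P$ is the Frattini
subgroup of $P$. By Fact~\ref{f:fin}(3), $N$ has a normal $3$-complement $R$.
It is characteristic in $K$ and thus normal in $G$. If $R\ne1$ then
\eqref{eq:nofix} and Lemma~\ref{lm:coinv} give $\Hom_R(T,\F_3)=0$, which
contradicts $\Hom_K(T,\F_3)\ne0$. Hence $R=1$ and $K$ is a non-trivial
$3$-group.

The elements of order dividing $3$ in the centre of $K$ now form a non-zero
vector space over $\F_3$. The group $G/K$ of order $2$ acts on this space and
has an eigenvector. The eigenvector generates a normal subgroup of $G$ of order
$3$, contrary to Convention~\ref{cv:irr}.
\end{proof}

The next lemma is the counting argument of Gasch\"utz \cite{Ga59}, carried out
relative to the subgroup $F$.

\begin{lemma}\label{lm:fin}
Let $g_1,\dots,g_n$ generate $G$ and let $m\ge1$. There are
$\gamma_1,\dots,\gamma_n\in\Delta$ with linear parts $g_1,\dots,g_n$ which,
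together with $F$, generate $\Delta$ modulo $mT$.
\end{lemma}

\begin{proof}
Take a series $T=T_0>T_1>\dots>T_k=mT$ of $G$-modules with simple factors.
Arbitrary lifts of the elements $g_i$ generate $\Delta$ modulo $T_0$. Suppose
that $F$ and $\gamma_1,\dots,\gamma_n$ generate $\Delta$ modulo $T_j$. We work in
$\overline\Delta=\Delta/T_{j+1}$, where $S=T_j/T_{j+1}$ is an abelian minimal
normal subgroup.

There are $|S|^n$ tuples $(s_1\overline\gamma_1,\dots,s_n\overline\gamma_n)$
with $s_i\in S$. Together with $\overline F$, each of them generates either
$\overline\Delta$ or a complement of $S$ containing $\overline F$. A complement
meets every coset of $S$ in one element, so it arises from at most one tuple.

A complement $C$ is the zero set of the cocycle $sc\mapsto s$, where $s\in S$
and $c\in C$. Hence distinct complements containing $\overline F$ give distinct
non-zero cocycles $\Delta\to S$ vanishing on $F$. By Lemma~\ref{lm:coc}, there
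are fewer than $|S|^n$ such complements. So some tuple generates
$\overline\Delta$ together with $\overline F$, and we can proceed to $T_{j+1}$.
\end{proof}

A polycyclic group may need one generator more than its finite quotients do (see
\cite{LW}). This does not affect our bound. We show it by the usual method of
integral representation theory, in which one vector generates a lattice at
almost all primes and a second vector is chosen for the remaining ones.

\begin{lemma}\label{lm:all}
The group $\Delta$ is generated by $F$ and $n$ further elements.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:G}, we can fix generators $g_1,\dots,g_n$ of $G$. Let $\Phi$ be
the free group on $x_1,\dots,x_n$ and let $R$ be the kernel of the homomorphism
$\Phi\to G$, $x_i\mapsto g_i$. A theorem of Gasch\"utz \cite{Ga54} states that
\[
(R/R')\otimes\Q\cong\Q\oplus(\Q G)^{n-1}
\]
as $\Q G$-modules. Since $n\ge3$, there are $r_1,r_2\in R$ whose images form a
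basis of a free $\Q G$-submodule. This submodule is a direct summand, so a
$\Phi$-equivariant homomorphism $R\to V$ can take arbitrary values at $r_1$ and
$r_2$.

For $\mathbf t=(t_1,\dots,t_n)\in V^n$, let
$\partial_{\mathbf t}\colon\Phi\to V$ be the cocycle with
$\partial_{\mathbf t}(x_i)=t_i$. By Observation~\ref{ob:ext}, the linear mapping
\[
V^n\to V^2,\qquad
\mathbf t\mapsto(\partial_{\mathbf t}(r_1),\partial_{\mathbf t}(r_2)),
\]
is onto. Hence there is a positive multiple $m$ of $|G|$ such that the image of
$T^n$ contains $(mT)^2$.

Choose $\gamma=(\gamma_1,\dots,\gamma_n)$ for this $m$ by Lemma~\ref{lm:fin}.
The values $r_1(\gamma)$ and $r_2(\gamma)$ of the words $r_1$ and $r_2$ lie in
$T$. The translation part of $w(\gamma)$ is a cocycle in $w\in\Phi$. Therefore,
if we replace each $\gamma_i$ by $t_i\gamma_i$, the vector $r_j(\gamma)$ changes
by $\partial_{\mathbf t}(r_j)$. Using $\mathbf t\in(mT)^n$, we can thus move the
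pair $(r_1(\gamma),r_2(\gamma))$ to any pair $(u,v)$ congruent to it modulo
$m^2T$, without changing the elements $\gamma_i$ modulo $mT$.

Choose $u\ne0$ in the first congruence class. As $V$ is simple, the submodule
generated by $u$ has a finite index $\ell$ in $T$. If $q$ does not divide $m$
then $T/qT$ is a cyclic $G$-module. Indeed, $V$ is a direct summand of $\Q G$.
By the Brauer-Nesbitt theorem, the composition factors of $T/qT$, counted with
multiplicities, are then among those of $\F_qG$, and both modules are
semisimple. By the Chinese remainder theorem, we can choose $v$ in the second
congruence class so that it generates the module $T/qT$ for every $q$ which
divides $\ell$ and does not divide $m$.

Let $H$ be generated by $F$ and the modified elements $\gamma_i$, and put
$T_H=H\cap T$. Since $(mT)H=\Delta$, the group $H$ maps onto $G$, and $T_H$ is a
$G$-submodule with $T_H+mT=T$. Moreover, $T_H$ contains $u$ and $v$. Its index in
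$T$ therefore divides $\ell$, it is prime to $m$, and by the choice of $v$ it has
no other prime divisor. Hence $T_H=T$ and $H=\Delta$.
\end{proof}

\begin{theorem}\label{th:irr}
Every irreducible crystallographic group $\Delta$ of dimension $n$ satisfies
$\rho(\Delta)\le n$.
\end{theorem}

\begin{proof}
If the point group is trivial then $\Delta\cong\Z$. If it has a normal subgroup
of prime order, we use \eqref{eq:nofix} and Theorem~\ref{th:rot}. Otherwise we
use Lemma~\ref{lm:all}.
\end{proof}

\section{Groups and manifolds}

We can now finish the induction prepared in Section~2 and collect the
consequences.

\begin{theorem}\label{th:main}
Every finitely generated group $\Gamma$ of finite Hirsch length is generated by
a finite subgroup together with $h(\Gamma)$ elements.
\end{theorem}

\begin{proof}
We use induction on $h(\Gamma)$, and we may assume that $\Gamma$ is infinite.
Take a subnormal series with infinite cyclic and locally finite factors, and let
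$\Gamma_i/\Gamma_{i+1}$ be its first infinite factor from the top. The subgroup
$\Gamma_i$ has finite index, so it is finitely generated and the factor is
infinite cyclic. The normal core $N$ of $\Gamma_i$ in $\Gamma$ has finite index
and a non-trivial image in this factor. Hence $N/N'$ is infinite.

By Lemma~\ref{lm:quot}, $\Gamma$ maps onto an irreducible crystallographic group
of dimension $n\ge1$. By Theorem~\ref{th:irr} and Lemma~\ref{lm:red}, there is a
finitely generated subgroup $Y$ with $h(Y)\le h(\Gamma)-n$ and
$\rho(\Gamma)\le\rho(Y)+n$. The induction hypothesis gives $\rho(Y)\le h(Y)$,
and so $\rho(\Gamma)\le h(\Gamma)$.
\end{proof}

\begin{corollary}\label{cor:tf}
Every finitely generated torsion-free group $\Gamma$ of finite Hirsch length
satisfies $d(\Gamma)\le h(\Gamma)$. In particular, this holds for every
torsion-free virtually polycyclic group.
\end{corollary}

The conjecture of Dekimpe and Penninckx is a special case.

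\begin{corollary}\label{cor:DP}
Every Bieberbach group of dimension $n$ can be generated by $n$ elements.
\end{corollary}

\begin{example}
The bound is attained by $\Z^n$. It is also attained by $\Z^{n-1}\rtimes\Z$,
where the generator of $\Z$ acts as $-1$, because this group maps onto
$(\Z/2)^n$. The finite subgroup in Theorem~\ref{th:main} cannot be omitted: the
group $D_\infty^n$ has Hirsch length $n$ and maps onto $(\Z/2)^{2n}$.
\end{example}

By results of Hillman \cite{Hi} and of Hillman and Linnell \cite{HL}, an
elementary amenable group $\Gamma$ of finite integral cohomological dimension
$\cd\Gamma$ has finite Hirsch length, and $h(\Gamma)\le\cd\Gamma$. Such a group
is torsion-free. If it is finitely generated, Corollary~\ref{cor:tf} yields
\begin{equation}\label{eq:cd}
d(\Gamma)\le\cd\Gamma.
\end{equation}

\begin{theorem}\label{th:mfd}
Let $M$ be a closed aspherical $n$-manifold with an elementary amenable
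fundamental group, for instance a flat manifold, an almost flat manifold or an
infra-solvmanifold. Then
\begin{enumerate}
\item $\pi_1(M)$ can be generated by $n$ elements;
\item $\dim H_1(M;k)\le n$ for every field $k$;
\item every finite group which acts freely on $M$ can be generated by $n$
elements.
\end{enumerate}
\end{theorem}

\begin{proof}
The group $\pi_1(M)$ is finitely generated and has cohomological dimension $n$.
Hence (1) follows from \eqref{eq:cd}, and (2) follows from (1). If a finite
group $Q$ acts freely on $M$ then $M/Q$ satisfies the same assumptions as $M$,
and $\pi_1(M/Q)$ maps onto $Q$. This proves (3).
\end{proof}

For a torus and an elementary abelian group, part (3) is the theorem of
Yal\c{c}\i n \cite{Ya}. The finite subgroup in Theorem~\ref{th:main} also has a
geometric meaning for manifolds which are not aspherical.

\begin{corollary}\label{cor:ric}
Let $M$ be a closed Riemannian manifold of non-negative Ricci (respectively,
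sectional) curvature. There is a closed manifold $M_0$ of non-negative Ricci
(respectively, sectional) curvature, possibly a point, such that $\pi_1(M_0)$ is
finite, $\dim M_0\le\dim M$ and
\[
d(\pi_1(M))-\dim M\le d(\pi_1(M_0))-\dim M_0.
\]
\end{corollary}

\begin{proof}
By the theorem of Cheeger and Gromoll \cite{CG}, the universal cover of $M$ is a
Riemannian product $\R^k\times N$ with $N$ compact, the group $\pi_1(M)$ acts by
products of isometries of the two factors, and it is an extension of a finite
group by a crystallographic group of dimension $k$. By Theorem~\ref{th:main}, it
is generated by a finite subgroup $F$ and $k$ further elements. The group $F$
fixes a point of $\R^k$, so it acts freely on the simply connected manifold $N$.
We take $M_0=N/F$.
\end{proof}

Thus, under either curvature condition, the question whether
$d(\pi_1(M))\le\dim M$ is reduced to manifolds with a finite fundamental group.

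Gromov \cite{Gr81} suggested that the torus has the largest sum of Betti numbers
among closed $n$-manifolds of non-negative sectional curvature. For a flat
manifold, the transfer gives $\dim H_i(M;k)\le\binom ni$ whenever the
characteristic of $k$ does not divide the order of the holonomy group.
Theorem~\ref{th:mfd} removes this restriction for $i=1$. Our method does not
decide the general case.

\begin{ques}
Does $\dim H_i(M;\F_p)\le\binom ni$ hold for every closed flat $n$-manifold $M$
and for all $i$ and $p$?
\end{ques}

\end{document}
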